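\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\newcommand{\Hi}{\mathcal{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\dv}{\mathrm{div}}
\newenvironment{pf}[1][Proof]{\par\noindent\textbf{#1 : }}{\hfill$\square$\par\medskip}

\title{Euclidean distortion of regular graphs with large girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $k\geq 3$. We construct $k$-regular graphs of arbitrarily large girth $g$ which embed into a Hilbert space with distortion $O(g/\sqrt{\log\log g})$. This disproves the conjecture of Linial, London and Rabinovich that the distortion is at least linear in the girth. The graphs are obtained by twisting the divergence equation satisfied by the Haagerup cocycle. They have logarithmic girth and embed coarsely into a Hilbert space. When the degrees are only required to be at least $3$, we show that the lower bound $\Omega(\sqrt g)$ of Linial, Magen and Naor is optimal.
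\end{abstract}

\section{Introduction}

The \textbf{Euclidean distortion} $c_2(X)$ of a finite connected graph $X$ is the least $D$ for which some map $F$ from the vertices to a Hilbert space $\Hi$ satisfies
$$
d(x,y)\leq\|F(x)-F(y)\|\leq D\,d(x,y).
$$
Since the work of Linial, London and Rabinovich \cite{LLR}, it has been a central invariant of finite metric spaces, and one would like to know which features of a graph force it to be large. A spectral gap does so: an expander of bounded degree has distortion comparable to its diameter. Another such feature is a large \textbf{girth}, the length of a shortest cycle. Its effect is measured by the following theorem.

\begin{Thm}\label{ThmLMN}(\cite{LMN})
There is $c>0$ such that every finite connected graph $X$ of girth $g$, all of whose degrees are at least $3$, satisfies $c_2(X)\geq c\sqrt g$.
\end{Thm}

This result\footnote{Here is the Markov type argument of \cite{LMN}, which does not use regularity. Let $(Z_t)$ be the stationary simple random walk and let $t<g/2$. Each step moves away from $Z_0$ with probability at least $2/3$, so $\mathbb{E}\,d(Z_0,Z_t)\geq t/3$. The spectral theorem gives $\mathbb{E}\|F(Z_t)-F(Z_0)\|^2\leq tD^2$. Hence $D\geq\sqrt t/3$.} was obtained by Linial, Magen and Naor as a step towards a conjecture from \cite{LLR}, according to which $c_2(X)\geq cg$. They proved the conjectured bound for regular graphs with a uniform spectral gap. The problem of locating the truth between $\sqrt g$ and $g$ also appears in Linial's ICM address \cite{Li}. To our knowledge, no family with $c_2(X)=o(g)$ was known, regular or not.

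Our main result shows that the conjecture fails in every degree.

\begin{Thm}\label{main}
For every $k\geq 3$, there are a constant $C$ and finite connected $k$-regular graphs $X_n$, of girth $g_n\to\infty$, with the following properties.
\begin{enumerate}\renewcommand{\labelenumi}{(\roman{enumi})}
\item Both $\diam(X_n)$ and $\log|V(X_n)|$ are at most $Cg_n$.
\item There are $C$-Lipschitz maps $F_n:V(X_n)\to\Hi$ such that
$$
\|F_n(x)-F_n(y)\|^2\geq\min\{d(x,y),\log\log g_n\}.
$$
\item We have $c_2(X_n)\leq Cg_n/\sqrt{\log\log g_n}$.
\end{enumerate}
\end{Thm}

We do not determine the optimal order of magnitude for regular graphs. In the generality of Theorem \ref{ThmLMN}, however, a much shorter argument gives the exact answer.

\begin{Thm}\label{sharp}
There are finite connected graphs $X$ of arbitrarily large girth $g$, all of whose degrees are at least $3$, such that $c_2(X)\leq 23\sqrt g$. All their vertices but one have degree $3$ or $4$.
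\end{Thm}

The construction has a parallel in the study of regular trees by Gournay and Jolissaint \cite{GJ}. They determine the fastest growth of an equivariant map from such a tree to $\Hi$, which is of order $\sqrt d$. To realise it, they regard the Haagerup cocycle $\chi_{x_0\to x}$ as a flow whose divergence is concentrated at its two ends, and they correct this divergence without affecting the square root growth. We work with similar flows on finite graphs. A vertex will be encoded by a flow which is divergence-free except at one moving point. Moving this point changes the flow on a single edge, whereas two solutions of the same equation differ along a whole cycle. These two facts produce the square root growth.

For the usual divergence modulo $2$, this is the homology covering of Arzhantseva, Guentner and \v{S}pakula \cite{AGS}, with which Ostrovskii \cite{Os} built regular graphs of large girth and bounded distortion into $\ell^1$. Such coverings have an abelian deck group, and their diameter is exponentially larger than their girth. Our observation is that the two facts above do not require the divergence to be linear. We twist it by random permutations, much as the Burau representation twists homology. The number of flows then becomes only exponential in the girth.

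Theorem \ref{main} also has a consequence in coarse geometry. A sequence of graphs \textbf{embeds coarsely} into $\Hi$ if it admits uniformly Lipschitz maps $F_n$ with $\|F_n(x)-F_n(y)\|\geq\rho(d(x,y))$, for a single function $\rho$ tending to infinity. Regular graphs of degree at least $3$ whose girth tends to infinity never have Property A \cite{Wi}, yet those of \cite{AGS,Os} embed coarsely. Their girth is $O(\log\log|V|)$. We reach the largest possible order of magnitude.

\begin{Cor}\label{coarse}
For every $k\geq3$, there is a sequence of connected $k$-regular graphs which embeds coarsely into a Hilbert space, and whose girth tends to infinity and is comparable both to the diameter and to the logarithm of the number of vertices.
\end{Cor}

Section 2 contains a surgery lemma and the reduction of the Haagerup cocycle modulo $2$. These already give Theorem \ref{sharp}, in \S\ref{SecSharp}. In Section 3, we introduce the twisted flows and prove that they form a graph with few short cycles. In Section 4, we remove these cycles and reduce the diameter, which yields Theorem \ref{main} and Corollary \ref{coarse}.

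\section{The Haagerup cocycle and coverings}

\subsection{Definitions}\label{SecDef}

Graphs are finite and simple. They need not be connected, and the distance between different components is infinite. The distance between two edges is the least distance between their endpoints. A path may repeat vertices and edges. It is \textbf{reduced} if it never backtracks. A \textbf{loop} is a closed reduced path of positive length, with no condition at its basepoint. Every loop contains a cycle. A morphism of graphs is an \textbf{immersion} (resp. a \textbf{covering}) if it is injective (resp. bijective) on the neighbours of each vertex. The \textbf{$a$-subdivision} of a graph replaces each edge by a path of length $a$.

For an integer $\ell\geq1$, let $\kappa_\ell(X)$ be the least $\kappa\geq1$ for which there is a $\kappa$-Lipschitz map $F:V(X)\to\Hi$ with
\begin{equation}\label{lower}
\|F(x)-F(y)\|^2\geq\min\{d(x,y),\ell\}
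\end{equation}
for all $x,y$. If $X$ is connected and $\diam(X)\geq\ell$, then
\begin{equation}\label{distortion}
c_2(X)\leq\kappa_\ell(X)\,\frac{\diam(X)}{\sqrt\ell}.
\end{equation}
The value of $\kappa_\ell$ on a graph is the maximum of its values on the components, since these can be translated far apart. On a tree with basepoint $x_0$, the \textbf{Haagerup cocycle} sends $x$ to the unit flow $\chi_{x_0\to x}$ along the geodesic from $x_0$ to $x$. It satisfies $\|\chi_{x_0\to x}-\chi_{x_0\to y}\|^2=d(x,y)$. Therefore, $\kappa_\ell=1$ for every forest.

Our other maps come from finite families $(\phi_i)$ of functions on $V(X)$, with values in arbitrary sets. The map $F(x)=2^{-1/2}(\delta_{\phi_i(x)})_i$ then satisfies
\begin{equation}\label{hamming}
\|F(x)-F(y)\|^2=|\{i:\phi_i(x)\neq\phi_i(y)\}|.
\end{equation}

We will use the Lov\'asz local lemma twice (see Chapter 5 of \cite{AS}). Consider finitely many events $\mathcal A_i$, each independent of the family of those $\mathcal A_j$ with $j\notin I_i\cup\{i\}$. With positive probability none of them occurs, provided that there are weights $y_i\in[0,1)$ with
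$$
\mathbb P(\mathcal A_i)\leq y_i\prod_{j\in I_i}(1-y_j).
$$
In particular, it suffices that $e\cdot\max_i\mathbb P(\mathcal A_i)\cdot(\max_i|I_i|+1)\leq1$.

\subsection{Surgery along a forest}

A graph can be modified freely in a region which looks like a forest. The proof uses a partition of unity, in the manner of \cite{DG}.

\begin{Lem}\label{surgery}
Let $X,X'$ be graphs and let $W\subset V(X')$. Suppose that the $2\ell$-neighbourhood of $W$ induces a forest in $X'$. Suppose also that $X'-W$ is identified with a subgraph of $X$, in such a way that each vertex at distance at least $2$ from $W$ has the same degree in $X$ and in $X'$. Then $\kappa_\ell(X')\leq5\kappa_\ell(X)$.
\end{Lem}

\begin{pf}
Set $\kappa=\kappa_\ell(X)$. Let $U_1=V(X')\setminus W$ and let $U_2$ be the $2\ell$-neighbourhood of $W$. Let $F_1$ be the restriction to $U_1$ of an optimal map for $X$, and let $F_2$ be an optimal map for the forest $U_2$. Measuring distances in $X'$, define
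$$
\theta_i(x)=\min\{1,\ d(x,V(X')\setminus U_i)/\ell\}.
$$
At each vertex, one of $\theta_1,\theta_2$ equals $1$. If $\theta_i(x)=1$ and $y\in U_i$, then $F_i$ satisfies (\ref{lower}) at $x,y$ for the metric of $X'$. For $i=2$, this holds because distances increase in a subgraph. For $i=1$, it holds because a path of $X$ starting at $x$, of length less than $\ell$, is also a path of $X'$.

The Gaussian kernel is positive definite, so there are unit vectors $\xi_i(x)$, for $x\in U_i$, such that
$$
\langle\xi_i(x),\xi_i(y)\rangle=\exp\big(-\|F_i(x)-F_i(y)\|^2/\ell\big).
$$
Extend $\xi_i$ by zero and set $F=\sqrt{2\ell}\,(\theta_1\xi_1,\theta_2\xi_2)$. Along an edge, $\theta_i\xi_i$ moves by at most $1/\ell+\kappa\sqrt{2/\ell}$. Hence $F$ is $5\kappa$-Lipschitz.

Given $x$ and $y$, choose $i$ with $\theta_i(x)=1$. If $y\notin U_i$, then $\|F(x)-F(y)\|^2\geq2\ell$. Otherwise, put $u=\|F_i(x)-F_i(y)\|^2/\ell$. The squared distance from $\xi_i(x)$ to the line spanned by $\xi_i(y)$ is $1-e^{-2u}\geq\frac12\min\{u,1\}$. This gives (\ref{lower}).
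\end{pf}

\subsection{The Haagerup cocycle modulo 2}

Let $A$ be a connected graph with a basepoint $o$. Let $A'\to A$ be a covering of degree $m$, and denote by $o_1,\dots,o_m$ the fibre of $o$. A path of $A$ from $o$ to $u$ has $m$ lifts, joining the $o_i$ to the points $u_i$ of the fibre of $u$. Let $\omega_i\in\F_2^{E(A')}$ count, modulo $2$, how often the $i$-th lift crosses each edge. Its divergence is
$$
\partial\omega_i=\delta_{o_i}+\delta_{u_i},
$$
so that $(\omega_1,\dots,\omega_m)$ determines $u$ and all the $u_i$.

Let $B$ be the graph whose vertices are the tuples obtained in this way, with an edge for each prolongation of a path by one step. It is a connected covering of $A$, and
\begin{equation}\label{sizeB}
|V(B)|\leq2^{m^2|E(A)|}.
\end{equation}
For $m=1$, it is the covering used in \cite{AGS,Os}. For $\epsilon\in E(A)$ and $b\in V(B)$, let $\phi_\epsilon(b)$ be the restriction of the tuple $b$ to the edges above $\epsilon$. Crossing an edge of $B$ above $\epsilon$ changes no $\phi_{\epsilon'}$ with $\epsilon'\neq\epsilon$.

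\begin{Lem}\label{modtwo}
Suppose that $A$ has girth at least $\ell$, and let $b,b'\in V(B)$.
\begin{enumerate}\renewcommand{\labelenumi}{(\roman{enumi})}
\item There are at least $\min\{d(b,b'),\ell\}$ edges $\epsilon$ with $\phi_\epsilon(b)\neq\phi_\epsilon(b')$. In particular, $\kappa_\ell(B)=1$.
\item Let $\gamma$ be the projection to $A$ of a path from $b$ to $b'$. If $\gamma$ has an injective lift to $A'$, then $\phi_\epsilon(b)\neq\phi_\epsilon(b')$ for every edge $\epsilon$ of $\gamma$.
\end{enumerate}
\end{Lem}

\begin{pf}
Suppose that the set $D$ of edges in (i) has fewer than $\ell$ elements. It is then a forest, and its preimage in $A'$ is a disjoint union of copies of its components. The chain $\omega_i+\omega_i'$ is supported on this preimage and has divergence $\delta_{u_i}+\delta_{u_i'}$. So it is the geodesic from $u_i$ to $u_i'$ in this forest. Its projection is the geodesic of $D$ from $u$ to $u'$, which does not depend on $i$. The lift of this geodesic to $B$ joins $b$ to $b'$, whence $d(b,b')\leq|D|$. The value of $\kappa_\ell(B)$ follows from (\ref{hamming}).

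In (ii), the injective lift starts at some $u_i$, and $\omega_i+\omega_i'$ is the indicator of its edges.
\end{pf}

The purpose of allowing $m>1$ is to apply (ii) to long paths while keeping $B$ small.

\begin{Lem}\label{lifts}
Suppose that the degrees of $A$ are at most $k$, where $k\geq3$, and that $|V(A)|k^{R+1}<2^{R^2}$. Then $A$ has a covering of degree $3R^4$ in which each reduced path of length at most $R$ has an injective lift.
\end{Lem}

\begin{pf}
Take a random covering of degree $3R^2$, with an independent uniform matching above each edge. Reveal one lift of a given reduced path, step by step. As long as this lift is injective, its next vertex is uniform among at least $3R^2-R\geq2R^2$ points. So each step hits an earlier vertex with probability at most $1/(2R)$, and the lift is injective with probability at least $1/2$. There are at most $|V(A)|k^{R+1}$ paths to consider. The disjoint union of $R^2$ independent such coverings therefore works with positive probability.
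\end{pf}

\subsection{Proof of Theorem \ref{sharp}}\label{SecSharp}

Let $A$ be a connected cubic graph of girth at least $15\ell$, and let $B$ be the covering above with $m=1$. A shortest cycle of $B$ is isometrically embedded, so it contains three vertices at mutual distances at least $5\ell$. Extend them to a maximal set $Z$ with this property. Define $X$ by adding to $B$ one vertex $w$, adjacent to all the points of $Z$.

All the degrees of $X$ are at least $3$. Its girth $g$ is larger than $5\ell$, and its diameter is at most $10\ell$ by maximality of $Z$. Lemma \ref{surgery}, with $W=\{w\}$, gives $\kappa_\ell(X)\leq5$. By (\ref{distortion}), we obtain $c_2(X)\leq50\sqrt\ell\leq23\sqrt g$. \hfill$\square$

\medskip

With bounded degrees, the vertex $w$ has to be replaced by a tree of depth about $\log|V(B)|$. This is useful only if $\log|V(B)|$ is comparable to the girth, and this is what the twisting will achieve.

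\section{Twisting the divergence}

From now on, $k\geq3$ is fixed and $\ell$ is large in terms of $k$. The letter $C$ stands for constants which depend only on $k$.

\subsection{An immersion into an expander}

The flows will live on a graph $Y$, and their source will be steered by a second graph $A$. We need the source to visit most of $Y$, whichever reduced path is followed in $A$.

\begin{Lem}\label{control}
There is an integer $a$, depending only on $k$, with the following property. For each large $\ell$, there are connected graphs $A,Y$ and an immersion $p:A\to Y$ such that, with $N=|E(Y)|$ and $T=a(N+1)$:
\begin{enumerate}\renewcommand{\labelenumi}{(\roman{enumi})}
\item $Y$ has girth at least $\ell$, $|V(Y)|\leq N/8$ and $k^{25\ell}\leq N\leq e^{C\ell}$;
\item $A$ is the $a$-subdivision of a $k$-regular graph, its girth is at least $\ell$, and $|E(A)|\leq e^{CN}$;
\item the image of every reduced path of length $T$ in $A$ contains more than $3N/4$ different edges of $Y$.
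\end{enumerate}
\end{Lem}

\begin{pf}
Fix $\Delta\geq\max\{k,1024\}$ such that $\Delta-1$ is a prime congruent to $1$ modulo $4$. Choose a prime $r\equiv1\pmod4$ between $\Delta^{25\ell}$ and $2\Delta^{25\ell}$. By \cite{LPS}, there is a connected $\Delta$-regular Cayley graph $Y=\mathrm{Cay}(H,S)$, where $H$ is $\mathrm{PSL}_2(\F_r)$ or $\mathrm{PGL}_2(\F_r)$, with girth at least $2\log_{\Delta-1}r$ and second largest eigenvalue at most $2\sqrt{\Delta-1}\leq\Delta/2$. It satisfies (i).

We claim that a subgraph of $Y$ with at most $3N/4$ edges has spectral radius $\rho\leq\Delta-2$. Let $f$ be a non-negative unit eigenvector for $\rho$, and let $h$ be its component orthogonal to the constants on $V(Y)$. If $\|h\|\leq1/16$, expanding the quadratic form of the subgraph gives
$$
\rho\leq\Delta\big(\tfrac34+2\|h\|+\|h\|^2\big)\leq\Delta-2.
$$
Otherwise, we bound this form at $f$ by that of $Y$, and get $\rho\leq\Delta-\frac\Delta2\|h\|^2\leq\Delta-2$. This proves the claim. Consequently, such a subgraph contains at most $\sqrt N(\Delta-2)^t$ paths of length $t$ with a given origin.

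Choose $a\geq3$ so that $(\Delta-2)^a(\Delta-1)^{3-a}\leq1/(100k)$. By \cite{ES}, there is a $k$-regular graph $A_0$ of girth larger than $N$, with at most $e^{CN}$ vertices. At each vertex of $A_0$, assign distinct letters of $S$ to the $k$ outgoing oriented edges. Label each oriented edge by a reduced word of length $a$ beginning with the assigned letter, so that opposite orientations carry inverse words. Each edge has at least $(\Delta-1)^{a-3}$ admissible labels. We choose them uniformly and independently.

A reduced path of length $N$ in $A_0$ has distinct edges, and its label defines a path of $Y$ starting at the identity. Call it bad if the latter uses at most $3N/4$ different edges. This has probability at most
$$
2^N\sqrt N\,(\Delta-2)^{aN}(\Delta-1)^{(3-a)N}\leq(25k)^{-N}.
$$
A reduced path of length $N$ shares an edge with at most $2N^2k^N$ others. By the local lemma, some labelling has no bad path.

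In the $a$-subdivision $A_1$ of $A_0$, each oriented edge now carries one letter, and the edges leaving a vertex carry distinct letters. On $V(A_1)\times H$, join $(u,h)$ to $(u',hs)$ whenever $(u,u')$ is an edge with letter $s$. Let $A$ be a component of this covering of $A_1$, and put $p(u,h)=h$. Then $p$ is an immersion and (ii) holds. A reduced path of length $T$ in $A$ runs above $N$ complete consecutive edges of $A_0$. As $H$ acts on $Y$ by automorphisms, (iii) follows.
\end{pf}

\subsection{The graph of twisted flows}

Set $R=4N^4$. Lemma \ref{lifts} applies to $A$. Let $B\to A$ be the covering built from the resulting graph $A'$, and write again $p$ for the immersion $B\to A\to Y$. For $v\in V(Y)$, let $\sigma_v(b)$ be the family of the $\phi_\epsilon(b)$ such that $p(\epsilon)$ contains $v$. The construction of $B$ and Lemma \ref{modtwo}.(ii) give two properties.
\begin{enumerate}
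\item[(P1)] If $b\sim b'$ and $v\notin\{p(b),p(b')\}$, then $\sigma_v(b)=\sigma_v(b')$.
\item[(P2)] If a reduced path from $b$ to $b'$, of length between $1$ and $R$, contains a vertex above $v$, then $\sigma_v(b)\neq\sigma_v(b')$.
\end{enumerate}
In particular, the girth of $B$ is larger than $R$. By (\ref{sizeB}), we can fix integers $L$ and $M$ with
\begin{equation}\label{parameters}
R\leq L\leq e^{CN},\qquad|V(B)|\leq k^L,\qquad M=k^{\lceil14L/N\rceil}.
\end{equation}

For each $v\in V(Y)$, each value $\sigma$ of $\sigma_v$ and each edge $e$ containing $v$, let $\pi_{v,\sigma,e}$ be a permutation of $\Z/M\Z$. These permutations will be chosen later. The \textbf{twisted divergence} of $z:E(Y)\to\Z/M\Z$, relative to $b\in V(B)$, is
$$
(\dv_bz)(v)=\sum_{e\ni v}\pi_{v,\sigma_v(b),e}(z(e)).
$$
Let $X$ be the graph with vertex set
$$
V(X)=\{(b,z)\ :\ (\dv_bz)(v)=0\text{ for all }v\neq p(b)\},
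$$
in which $(b,z)\sim(b',z')$ if $b\sim b'$ and $z,z'$ agree outside the edge $\{p(b),p(b')\}$. This graph is not empty: the equations can be solved one at a time along a spanning tree of $Y$, from the leaves to $p(b)$. By (\ref{parameters}),
\begin{equation}\label{sizeX}
|V(X)|\leq k^LM^N\leq k^{16L}.
\end{equation}

\begin{Lem}\label{flows}
For any choice of the permutations, the projection $X\to B$ is a covering and $\kappa_\ell(X)\leq\sqrt2$.
\end{Lem}

\begin{pf}
Let $(b,z)\in V(X)$ and $b'\sim b$, and put $e=\{p(b),p(b')\}$. Suppose that $z'=z$ outside $e$. By (P1), $\dv_{b'}z'$ vanishes at all the vertices outside $e$. No equation is imposed at $p(b')$, and the equation at $p(b)$ has exactly one solution $z'(e)$. So the projection is a covering.

Apply (\ref{hamming}) to the functions $\phi_\epsilon(b)$, for $\epsilon\in E(A)$, and $z(e)$, for $e\in E(Y)$. At most two of them change along an edge of $X$. Suppose that $x=(b,z)$ and $x'=(b',z')$ are distinguished by $i$ functions of the first kind and $j$ of the second kind, with $i+j<\ell$. Lemma \ref{modtwo}.(i) gives $d(b,b')\leq i$. Lifting a geodesic, we find a vertex $(b',z'')$ within distance $i$ of $x$. The functions $z'$ and $z''$ differ on at most $i+j$ edges, and these edges form a forest in $Y$. Since $\dv_{b'}z'$ and $\dv_{b'}z''$ both vanish outside $p(b')$, this forest has no leaf other than $p(b')$. So it has no edge. Hence $z''=z'$ and $d(x,x')\leq i$, which proves (\ref{lower}).
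\end{pf}

The heart of the matter is the following estimate, to which the next subsection is devoted.

\begin{Lem}\label{fewloops}
The permutations can be chosen so that, for every $t\leq L$, each vertex of $X$ is the basepoint of at most $e^{t/N}$ loops of length $t$.
\end{Lem}

\subsection{Proof of Lemma \ref{fewloops}}

We adapt the method of free steps and coincidences of Broder and Shamir \cite{BS}. Let $(b_t,z_t)_{t\geq0}$ be a path in $X$. For $t\geq1$, its $t$-th step leaves the vertex $v_t=p(b_{t-1})$ of $Y$ through the edge $e_t=\{p(b_{t-1}),p(b_t)\}$. The \textbf{key} of this step is $K_t=(v_t,\sigma_{v_t}(b_t))$. The function $z_t$ equals $z_{t-1}$ outside $e_t$, and $z_t(e_t)$ is determined by
\begin{equation}\label{recursion}
\sum_{e\ni v_t}\pi_{K_t,e}(z_t(e))=0.
\end{equation}
We say that the step $t$ is:
\begin{itemize}
\item \textbf{new} if $z_t(e_t)\notin\{z_0(e_t),\dots,z_{t-1}(e_t)\}$;
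\item \textbf{free} if there is an edge $e\neq e_t$ containing $v_t$, such that no step $t'<t$ has both $K_{t'}=K_t$ and $z_{t'}(e)=z_t(e)$;
\item a \textbf{coincidence} if it is free but not new.
\end{itemize}
These notions depend only on the path up to time $t$. Two remarks will be useful.
\begin{enumerate}
\item[(a)] If $0<t-t'\leq R$ and the path is reduced between the times $t'$ and $t$, then $K_{t'}\neq K_t$. This follows from (P2), as $b_{t-1}$ lies above $v_t$.
\item[(b)] If the step $t$ is new and the step $t+1$ does not backtrack, then the step $t+1$ is free. Indeed, $e_t$ contains $v_{t+1}$, and $e_t\neq e_{t+1}$ because $p$ is an immersion. The value $z_{t+1}(e_t)=z_t(e_t)$ did not occur on $e_t$ before time $t$, and $K_t\neq K_{t+1}$.
\end{enumerate}
The argument is divided into three claims, the last of which is Lemma \ref{fewloops}.

\begin{Lem}
\begin{enumerate}
\item\label{claim1} The permutations can be chosen so that every path of length at most $12L$ in $X$ has fewer than $3N$ coincidences.
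\item\label{claim2} Consider a concatenation of loops with a common basepoint. If the last loop contains $T$ consecutive new steps, then it contains at least $N/4$ coincidences.
\item\label{claim3} With the permutations of Claim \ref{claim1}, each vertex is the basepoint of at most $e^{t/N}$ loops of any given length $t\leq L$.
\end{enumerate}
\end{Lem}

\noindent\textbf{Proof of Claim \ref{claim1} : } Choose the permutations uniformly and independently, and put $s=12L$. Fix a path of length $s$ in $B$ and an arbitrary function $z_0$. The recursion (\ref{recursion}) and the three notions above make sense whether or not $(b_0,z_0)$ belongs to $X$.

At the step $t$, we reveal only the values of the permutations which occur in (\ref{recursion}). Given the first $t-1$ steps, the permutations are independent, and each is uniform subject to its revealed values. Moreover, we already know whether the step $t$ is free. Suppose that it is, because of an edge $e$. Then $\pi_{K_t,e}(z_t(e))$ is uniform on a set of at least $M-s$ elements. Once the other permutations are fixed, $z_t(e_t)$ is an injective function of this value. So the step is a coincidence with conditional probability at most $s/(M-s)$.

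The probability of at least $3N$ coincidences is therefore at most
$$
\binom{s}{3N}\Big(\frac s{M-s}\Big)^{3N}\leq\Big(\frac{s^2}{M-s}\Big)^{3N}\leq M^{-2N}.
$$
The last inequality holds for large $\ell$, since $L\geq N^2$ gives $M\geq k^{\sqrt L}$. The number of choices for the path of $B$ and for $z_0$ is at most $k^{13L}M^N<M^{2N}$. A union bound proves the claim for paths of length $s$, and shorter paths can be prolonged.

\medskip

\noindent\textbf{Proof of Claim \ref{claim2} : } Suppose that the last loop has fewer than $N/4$ coincidences. Let $t_0+1,\dots,t_1=t_0+T$ be its last run of $T$ consecutive new steps. Let $t_2$ be the minimum of $t_0+R$ and the final time. We call $z_t(e)$ \emph{old} if it belongs to $\{z_0(e),\dots,z_{t_0}(e)\}$. For $t_1\leq t\leq t_2$, set
$$
O_t=\{e\in E(Y)\ :\ z_{t'}(e)\text{ is old for some }t'\in[t_1,t]\}.
$$
An edge crossed during the run does not carry an old value at time $t_1$. So $|O_{t_1}|<N/4$, by Lemma \ref{control}.(iii).

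Let $t\in(t_1,t_2]$ be a step which is not free. For each edge $e\neq e_t$ containing $v_t$, there is $t'<t$ with $K_{t'}=K_t$ and $z_{t'}(e)=z_t(e)=z_{t-1}(e)$. By (a), $t'\leq t_0$. Thus,
\begin{equation}\label{surrounded}
\text{all the edges containing $v_t$, except possibly $e_t$, belong to }O_{t-1}.
\end{equation}
The set $O_t$ gains at most the edge $e_t$ at the step $t$, and gains nothing if this step is new. If it grows at a step which is not free, then it contains all the edges at $v_t$ afterwards, by (\ref{surrounded}). This happens at most once for each vertex of $Y$. Any other growth comes from a coincidence. Hence
$$
|O_{t_2}|<\frac N4+\frac N8+\frac N4=\frac{5N}8.
$$
At the final time, the flow equals $z_0$ and all its values are old. So $t_2$ is not the final time, which means that $t_2=t_0+R$.

By (\ref{surrounded}) again, a step in $(t_1,t_2]$ which is not free crosses either an edge of $O_{t_2}$, or the only edge at $v_t$ outside $O_{t_2}$. Together, these steps cross fewer than $5N/8+N/8=3N/4$ different edges. By Lemma \ref{control}.(iii), any $T$ consecutive steps in $(t_1,t_2]$ include a free one.

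Now take $2T$ consecutive steps in $(t_1,t_2]$, and suppose that none is a coincidence. One of the first $T$ is free, hence new. By (b) and induction, all the following ones are new. This contradicts the choice of the last run. So $(t_1,t_2]$ contains at least $\lfloor(R-T)/(2T)\rfloor\geq N/4$ coincidences, contrary to our assumption.

\medskip

\noindent\textbf{Proof of Claim \ref{claim3} : } Fix $x\in V(X)$. Consider the sequences $\gamma_1,\dots,\gamma_j$ of loops at $x$, of lengths at most $L$, such that each $\gamma_i$ contains $T$ consecutive new steps of the concatenation $\gamma_1\cdots\gamma_j$. By the first two claims, $j\leq11$. Fix such a sequence, possibly empty, with $j$ maximal.

Let $\gamma$ be a loop at $x$ of length $t\leq L$. Since $X$ covers $B$, we have $t>R$. We regard $\gamma$ as the end of the path $\gamma_1\cdots\gamma_j\gamma$, whose length is at most $12L$. By maximality of $j$, any $T$ consecutive steps of $\gamma$ include one which is not new. By Claim \ref{claim1}, any $3NT$ consecutive steps of $\gamma$ then include one which is not free.

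Cut $\gamma$ into blocks whose lengths depend only on $t$ and lie between $R/4$ and $R/2$. Note that $R/4\geq3NT$. We count the possibilities for a block, given the previous ones. Among its last $3NT$ steps, choose one which is not free. Its key has occurred before, and by (a) it did so before the beginning of the block. This leaves at most $12L$ possibilities for the key.

The key determines the part of the block which ends with the chosen step. Indeed, let $\beta,\beta'$ be distinct reduced paths of $B$ with the same origin and with lengths at most $R/2$, whose last steps both leave a vertex above $v$. The reduction of $\beta^{-1}\beta'$ contains the last edge of $\beta$ or the last edge of $\beta'$, hence a vertex above $v$. By (P2), $\sigma_v$ takes different values at the ends of $\beta$ and $\beta'$, so the two keys differ.

There are at most $k^{3NT}$ choices for the rest of the block. The number of loops $\gamma$ is thus at most
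$$
\big(12L\,k^{3NT}\big)^{4t/R}\leq\exp\big(CN^2\cdot t/N^4\big)\leq e^{t/N},
$$
where we used (\ref{parameters}) and $T=a(N+1)$. \hfill$\square$

\section{Proof of Theorem \ref{main}}

We keep the notation of Section 3, with the permutations given by Lemma \ref{fewloops}. Two applications of Lemma \ref{surgery} remain.

\subsection{Removing the short cycles}

\begin{Lem}\label{cut}
There is a set $J$ of edges of $X$, at mutual distances larger than $5\ell$, which meets every cycle of length at most $L$.
\end{Lem}

\begin{pf}
At most $D=k^{11\ell}$ edges lie within distance $10\ell+1$ of a given edge, and $16D^2\leq N$. Mark the edges independently with probability $1/(2D)$. Let $J$ consist of the marked edges with no other marked edge within distance $5\ell$. Each edge belongs to $J$ with probability at least $1/(4D)$.

A cycle $\gamma$ of length $t\leq L$ contains at least $t/D$ edges at mutual distances larger than $10\ell+1$. These belong to $J$ independently. So $\gamma$ misses $J$ with probability at most $e^{-t/(4D^2)}\leq e^{-4t/N}$. We give this event the weight $y_\gamma=e^{-2t/N}$, which is at most $1/2$ since $t>R$.

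The event is independent of those attached to the cycles at distance more than $10\ell+1$ from $\gamma$. By Lemma \ref{fewloops}, the remaining cycles $\gamma'$ of length at most $L$ have total weight at most
$$
tD\sum_{t'>R}e^{t'/N}e^{-2t'/N}\leq tDNe^{-R/N}\leq t/N.
$$
Hence $y_\gamma\prod(1-y_{\gamma'})\geq e^{-4t/N}$, and the local lemma applies.
\end{pf}

We now unfold $X$ along $J$, using the group $\mathrm{SL}_2$ as in Margulis's construction of graphs with large girth \cite{Ma}.

\begin{Lem}\label{unfold}
There is a connected $k$-regular graph $X''$ of girth larger than $L/a$, with $|V(X'')|\leq e^{CL}$ and $\kappa_\ell(X'')\leq C$.
\end{Lem}

\begin{pf}
Take a prime $P$ between $k^{20L}$ and $2k^{20L}$. Orient the edges $f\in J$. By (\ref{sizeX}), we can assign distinct elements $\alpha_f\in\F_P$ to them. The matrices
$$
n_f=\begin{pmatrix}\alpha_f\\1\end{pmatrix}\begin{pmatrix}1&-\alpha_f\end{pmatrix}
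$$
have square zero, and $n_{f_1}\cdots n_{f_j}\neq0$ whenever consecutive $f_i$ are distinct. For $\tau\in\F_P$, put $h_f=1+\tau n_f\in\mathrm{SL}_2(\F_P)$. Let $X'$ be the following covering of $X$, with vertex set $V(X)\times\mathrm{SL}_2(\F_P)$. Crossing $f\in J$ multiplies the second coordinate on the right by $h_f^{\pm1}$, according to the direction. The other edges leave it unchanged.

The graph $X\setminus J$ has no loop of length at most $L$. Therefore, the crossings of $J$ along a loop of $X$ of length at most $L$ spell a non-empty reduced word $f_1^{m_1}\cdots f_j^{m_j}$, with $f_i\neq f_{i+1}$ and $0<|m_i|\leq L<P$. The product $\prod_i(1+m_i\tau n_{f_i})$ is a polynomial in $\tau$ of degree exactly $j$, where $1\leq j\leq L$. It equals the identity for at most $L$ values of $\tau$. There are at most $k^{17L+1}$ such loops, and $Lk^{17L+1}<P$. So we can choose $\tau$ such that $X'$ has girth larger than $L$.

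Let $W$ be the set of endpoints of the edges of $X'$ above $J$. These edges are at mutual distances larger than $5\ell$, by Lemma \ref{cut} and because $X$ has girth larger than $R$. So the $2\ell$-neighbourhood of $W$ induces a forest. Outside $W$, the graph $X'$ coincides with a disjoint union of copies of $X$. Lemmas \ref{surgery} and \ref{flows} give $\kappa_\ell(X')\leq5\sqrt2$.

Finally, $X'$ covers $A$, so it is the $a$-subdivision of a $k$-regular graph. Let $X''$ be a component of the latter. Restricting an optimal map for $X'$, we get $\kappa_\ell(X'')\leq5\sqrt2\,a$.
\end{pf}

\subsection{Reducing the diameter}

\begin{Lem}\label{final}
There is a connected $k$-regular graph $\Gamma$ of girth at least $L/C$, with $\diam(\Gamma)\leq CL$, $|V(\Gamma)|\leq e^{CL}$ and $\kappa_\ell(\Gamma)\leq C$.
\end{Lem}

\begin{pf}
Put $\lambda=\lfloor L/(10a)\rfloor$ and choose a maximal set of edges of $X''$ at mutual distances at least $\lambda$. Their $\lambda$-neighbourhoods cover $X''$. Each has at most $4(k-1)^\lambda$ vertices, whereas the girth of $X''$ forces $|V(X'')|\geq(k-1)^{4\lambda}$. So the set has at least $2k$ elements. Discarding fewer than $k$ of them, we obtain a set $Z$ with $|Z|\geq k$ and $|Z|\equiv1\pmod{k-2}$.

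Every vertex is within distance $CL$ of an endpoint of $Z$. Indeed, consider a shortest path from this vertex to such an endpoint. Each of its vertices at distance more than $\lambda$ from its end lies within distance $\lambda$ of a discarded edge, and each discarded edge accounts for at most $2\lambda+2$ of them. Note that this path uses no edge of $Z$.

A tree with $j$ inner vertices, all of degree $k$, has $(k-2)j+2$ leaves. Filling the levels one after the other, we obtain such a tree with $2|Z|$ leaves and diameter at most $C\log|Z|\leq CL$. Define $\Gamma$ by deleting the edges of $Z$ from $X''$ and identifying their endpoints with the leaves of this tree. The graph $\Gamma$ is $k$-regular and connected, and its diameter and size are as required.

Two distinct leaves are at distance at least $\lambda$ in $X''\setminus Z$. Hence $\Gamma$ has girth at least $\lambda$. Since $\lambda>4\ell+1$, the $2\ell$-neighbourhood of the added tree induces a tree. Lemma \ref{surgery}, applied to the vertex set $W$ of the added tree, gives $\kappa_\ell(\Gamma)\leq5\kappa_\ell(X'')$.
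\end{pf}

\subsection{Conclusion and coarse embeddings}

Let $\ell$ tend to infinity, and take for $X_n$ the graphs $\Gamma$ of Lemma \ref{final}. The girth $g$ of $\Gamma$ satisfies
$$
L/C\leq g\leq2\,\diam(\Gamma)+1\leq CL.
$$
So it tends to infinity, and Claim (i) of Theorem \ref{main} holds. From $L\leq e^{CN}$ and $N\leq e^{C\ell}$, we get $\log\log g\leq C\ell$. Claim (ii) then follows from $\kappa_\ell(\Gamma)\leq C$, after multiplying the map by a constant. Since $\diam(\Gamma)\geq\ell$, the inequality (\ref{distortion}) gives
$$
c_2(\Gamma)\leq\frac{CL}{\sqrt\ell}\leq\frac{Cg}{\sqrt{\log\log g}},
$$
which is Claim (iii). \hfill$\square$

\medskip

\begin{pf}[Proof of Corollary \ref{coarse}]
The girth of a connected $k$-regular graph is at most a constant times its diameter, and at most a constant times the logarithm of its size. Theorem \ref{main}.(i) provides the reverse inequalities. It also shows that $g_n\geq d(x,y)/C$ for all $x,y\in V(X_n)$. By Theorem \ref{main}.(ii), we obtain
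$$
\|F_n(x)-F_n(y)\|^2\geq\log\log\big(d(x,y)/C\big)
$$
as soon as $d(x,y)$ exceeds a constant independent of $n$. The right-hand side tends to infinity with $d(x,y)$.
\end{pf}

\end{document}
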